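\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\opt}{\operatorname{opt}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}

\title{Planar matching has a sketch of polylogarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cost of a minimum Euclidean perfect matching of a subset of the $\Delta\times\Delta$ grid is shown to be determined, up to a universal constant factor, by $(\log\Delta)^{O(1)}$ random parities. This gives a one-pass constant-factor approximation in polylogarithmic space for streams with insertions and deletions, improving the factor $O(\log \Delta)$ obtained by Indyk in 2004.
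\end{abstract}

\maketitle

\section{Introduction}

Write $[\Delta]=\{1,\dots,\Delta\}$. For $T\subset[\Delta]^2$ of even cardinality, let $\opt(T)$ be the least total Euclidean length of a perfect matching of $T$. We prove the following.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that for every $\Delta\ge 3$ there are $n\le C(\log\Delta)^C$, a random linear map $\mathsf S:\F_2^{[\Delta]^2}\to\F_2^n$ and an estimator with the following property. For every $T\subset[\Delta]^2$ of even cardinality, with probability at least $2/3$ the estimator computes from $\mathsf S$ and $\mathsf S(\mathbf 1_T)$ a number between $\opt(T)$ and $C\opt(T)$. Both $\mathsf S$ and the estimator can be evaluated with $C(\log\Delta)^C$ bits of memory, including all random bits.
\end{theorem}

In the dynamic geometric streaming model of Indyk~\cite{Ind}, a multiset in $[\Delta]^2$ is presented as a sequence of insertions and deletions, which is read once. Indyk showed that in polylogarithmic space one can estimate the cost of its minimum perfect matching within a factor $O(\log\Delta)$. His work left the following problem open.

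\begin{problem}\label{prob}
Can the cost of a minimum perfect matching of a dynamic stream of points in $[\Delta]^2$ be estimated within a constant factor, in one pass and $(\log\Delta)^{O(1)}$ space?
\end{problem}

By the triangle inequality, a multiset has the same matching cost as the set $T$ of its points of odd multiplicity. Each update adds one column of $\mathsf S$ to $\mathsf S(\mathbf 1_T)$. So Theorem~\ref{thm:main} answers Problem~\ref{prob} positively.

Several other basic problems in this model have long had constant-factor, or even $(1+\varepsilon)$-factor, algorithms in small space. These include the minimum spanning tree~\cite{FIS}, facility location~\cite{LS,CLMS} and $k$-median~\cite{FS}; see~\cite{CJKV} for Steiner forest and for an overview. For the bichromatic version of matching, which is the earth mover distance, \cite{ADIW} obtains a factor $O(1/\varepsilon)$ in space $\Delta^{\varepsilon}(\log\Delta)^{O(1)}$. That is a different problem, and Theorem~\ref{thm:main} makes no claim about it. For matching itself, we know of no earlier improvement on~\cite{Ind} in polylogarithmic space.

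The estimator of~\cite{Ind} is the sum of the side lengths of those squares of a randomly shifted quadtree that contain an odd number of points. On symmetric differences its expectation is an $\ell_1$ metric. Proposition~\ref{prop:barrier} below shows that every estimator of this kind loses a factor of order $\log\Delta$.

\subsection{On the proof of Theorem~\ref{thm:main}}
A quadtree overpays for two reasons. Its straight cuts split short matched pairs, which creates odd squares at every larger scale. It also pays separately for many scales along a curve that could have been bought once.

We use one object to address both. Call a square heavy if many lines through it meet small squares in which random rectangles are often odd. Below a given square we follow the heavy squares from each scale to the next, and we trim one end off each small connected group of them. The result is a tree. It lets us bend a random line so that the line avoids the short pairs, using only information from near the original line. A square is flagged if the bent cuts still produce odd sets there. We buy a connected set along the trees of a flagged square, after which the smaller flagged squares near those trees are free. The total payment is a number $W$, defined in Section~\ref{sec:W}.

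In Section~\ref{sec:lower}, the Lov\'asz local lemma turns the purchased sets into a matching, so $\opt(T)\lesssim W$.\footnote{We write $x\lesssim y$ or $y\gtrsim x$ if $x\le Ky$ for a universal constant $K$, and $x\asymp y$ if $x\lesssim y\lesssim x$.} In Section~\ref{sec:upper}, each purchase is charged to a part of an optimal matching that stays away from all smaller flagged squares, so $W\lesssim\opt(T)$. Although $W$ involves all scales, its definition nests the operation ``inspect the squares near a random line'' only a bounded number of times. Each nesting costs a polylogarithmic factor in space, which leads to the sketch in Section~\ref{sec:sketch}.

Several ingredients are borrowed. Estimating a connection cost by counting small components comes from~\cite{CRT,FIS}. Assigning a point to the first random set that contains it is in the manner of~\cite{CKR}. The trees and their packing estimates resemble the stopping time constructions of quantitative rectifiability~\cite{Jon,DS}.

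\subsection{Further results and questions}
By linearity, Theorem~\ref{thm:main} sketches the metric $\opt(A\triangle B)$ on subsets of $[\Delta]^2$ of even cardinality. This metric is nevertheless far from being of negative type.

\begin{proposition}\label{prop:barrier}
Suppose that a map $f$ into $\ell_2$ satisfies $\opt(A\triangle B)\le\|f(A)-f(B)\|_2^2\le D\opt(A\triangle B)$ for all $A,B\subset[\Delta]^2$ of even cardinality. Then $D\gtrsim\log\Delta$.
\end{proposition}

This follows from an inequality of Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald, by the argument that they apply to traveling salesman tours; see~\cite{GO} for the $L_1$ distortion of the earth mover distance. Let $X\subset[\Delta]^2$ be uniformly random, let $Y_p$ contain each point independently with probability $p$, and let $Z$ be a uniformly random subset of the union of a random row and a random column, with $X,Y_p,Z$ independent. By~\cite[Proposition~1.4]{ACC}, every $\ell_2$-valued function $g$ on the subsets of $[\Delta]^2$ satisfies
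\[
\int_0^1\E\|g(X\triangle Y_p)-g(X)\|_2^2\,\frac{\mathrm dp}{p^{3/2}}\lesssim\Delta\,\E\|g(X\triangle Z)-g(X)\|_2^2 .
\]
Let $\bar A$ be whichever of $A$ and $A\triangle\{(1,1)\}$ has even cardinality, and take $g(A)=f(\bar A)$. Since $\opt(\bar Z)\lesssim\Delta$, the right side is $O(D\Delta^2)$. If $p\ge\Delta^{-2}$, then $\bar Y_p$ has on average $\gtrsim p\Delta^2$ points at distance at least $1/(10\sqrt p)$ from all its other points. Hence $\E\opt(\bar Y_p)\gtrsim\Delta^2\sqrt p$, and the left side is $\gtrsim\Delta^2\log\Delta$. This proves Proposition~\ref{prop:barrier}.

The constant $C$ in Theorem~\ref{thm:main} is large, and we bound only the space, not the running time.

\begin{question}
Does Theorem~\ref{thm:main} hold in every fixed dimension, and with polylogarithmic time per update?
\end{question}

\section{Notation and terminology}\label{sec:notation}

We may assume that $\Delta$ exceeds a large universal constant. Fix $T\neq\emptyset$ and write $\opt=\opt(T)$; on the empty set the estimator will return $0$. Put
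\[
b=2^{10},\qquad r_j=b^j,\qquad m=\lceil\log_b\Delta\rceil .
\]
For $0\le j\le m$, a \emph{square} of level $\ell(Q)=j$ and size $r(Q)=r_j$ is a set $Q=r_j(v+[0,1)^2)$ with $v\in\Z^2$. Parents, children and ancestors are defined by inclusion. Squares of level $0$ are \emph{cells}, and we identify $v\in T$ with the cell $v+[0,1)^2$. The word ``first'' refers to a fixed linear order on the squares.

Let $Q[t]$ be the half-open box concentric with $Q$ of side $(2t+1)r(Q)$. If $t\le500$, then every square contained in $Q[t]$ has level at most $\ell(Q)$. Distances between sets are measured in $\ell_\infty$. \emph{Lines} and \emph{rectangles} are axis-parallel with integer coordinates, and rectangles are half-open. A finite set $S$ of cells is \emph{odd} or \emph{even} according to the \emph{parity} $|S\cap T|\bmod 2$. Its boundary $\partial S$ is a set of unit lattice edges.

Let $\pi(E)$ be the larger of the lengths of the two coordinate projections of $E$. For a finite family $\mathcal P$ of squares and $t\ge1$, we have
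\begin{equation}\label{eq:fat}
\pi\Big(\bigcup_{P\in\mathcal P}P[t]\Big)\le(2t+1)\,\pi\Big(\bigcup\mathcal P\Big).
\end{equation}
There is also a subfamily $\mathcal P'$ such that the sets $P[t]$, $P\in\mathcal P'$, have disjoint projections on one axis and
\begin{equation}\label{eq:vitali}
\sum_{P\in\mathcal P'}r(P)\ge\frac{1}{4t+2}\,\pi\Big(\bigcup\mathcal P\Big).
\end{equation}
For~\eqref{eq:fat}, dilate the components of a projection. For~\eqref{eq:vitali}, split a minimal subcover by intervals into two disjoint families.

Fix an optimal matching and join each matched pair by a shortest path of side-adjacent cells. Let $F$ be the set of cells on these paths, so that $|T|\le|F|\le3\opt$. For a lattice edge $e$, let $\chi(e)\in\F_2$ be the number of times the paths cross $e$, and extend $\chi$ additively. If $\chi(e)=1$, then both cells next to $e$ belong to $F$. Every finite set $S$ of cells satisfies
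\begin{equation}\label{eq:stokes}
|S\cap T|\equiv\chi(\partial S)\pmod 2 .
\end{equation}
The objects $F$ and $\chi$ are used only in the analysis.

We use the Lov\'asz local lemma~\cite{AS} in the following form. Suppose that each of finitely many events is determined by some of a collection of independent variables, has probability at most $p$, and shares variables with at most $d$ of the other events. If $ep(d+1)\le1$, then some outcome avoids all the events. In our two applications $d$ is bounded in terms of $b$. Fix a universal $\tau\in(0,1/8)$ such that $p=2\tau$ is allowed in both, and then a universal $\theta>0$ that is sufficiently small in terms of $b$ and $\tau$.

Finally, let $u$ be a function on the squares of positive level. A \emph{threshold set for $u$ at $t$} is any family $\D$ with $\{u\ge2t\}\subset\D\subset\{u\ge t\}$. This slack will absorb sampling errors.

\section{The quantity $W$}\label{sec:W}

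\subsection{Heavy squares}
Two distinct squares are \emph{adjacent} if their closures meet and their levels differ by at most $1$. Choose in every square an independent uniformly random lattice point, its \emph{base point}. For adjacent $P,P'$, let $\gamma(P,P')$ be the lattice path that leaves the base point of the first of them horizontally and reaches that of the other vertically. Put $\gamma(P,P)=\emptyset$. If $\ell(P')\le\ell(P)$, then
\begin{equation}\label{eq:cross}
\Pr\big[\chi(\gamma(P,P'))=1\big]\le\frac{2b\,\pi(F\cap P[2])}{r(P)},
\end{equation}
because each leg lies on a line whose coordinate is uniform among at least $r(P)/b$ integers.

Let $\ell(Q)\ge1$. A \emph{triangle of $Q$} consists of three pairwise adjacent squares of level at most $\ell(Q)$, one of which is $Q$. Its three paths add up modulo $2$ to the boundary of a possibly empty rectangle. Indeed, if the base points in order are $(x_i,y_i)$, then its sides have coordinates $x_2,x_3,y_1,y_2$. The triangle is called odd if this rectangle is odd.

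Let $\D_0$ be a threshold set at $\tau$ for the largest probability that a triangle of $Q$ is odd. Its members are called \emph{marked}. For $k=0,1,2$, let $\D_{k+1}$ be a threshold set at $\theta$ for
\[
\sigma_k(Q)=\frac1{r(Q)}\,\pi\Big(\bigcup\{P\in\D_k:\ P\subset Q[20]\}\Big).
\]
Then $\D_0\subset\D_1\subset\D_2\subset\D_3$. The squares in $\D_3$ are \emph{heavy}. All other squares, including all cells, are \emph{light}.

For every light $P$, choose a rectangle $R_P\supseteq P$ such that
\begin{equation}\label{eq:free}
\text{each lattice point of $\partial R_P$ lies in $P[1]$ and in no square of $\D_2$ of level at most $\ell(P)$.}
\end{equation}
For a cell take $R_P=P$. Otherwise each side has $r(P)$ available positions, of which at most $2\theta r(P)$ are excluded, since $\sigma_2(P)<2\theta$.

For a finite set $E$ of cells, let $H(E)$ be the least total size of a cover of $E$ by squares. Thus $\pi(E)\le H(E)\le|E|$. The next lemma is a version of the weak type inequality for Hausdorff content; compare~\cite{OV}.

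\begin{lemma}\label{lem:content}
Every heavy $Q$ satisfies $H(F\cap Q[62])\gtrsim r(Q)$. Consequently,
\begin{equation}\label{eq:heavy}
\sum_{Q\in\D_3}r(Q)\lesssim m\opt .
\end{equation}
\end{lemma}

\begin{proof}
We find universal constants $c_k\in(0,1]$ such that $H(F\cap Q[2+20k])\ge c_kr(Q)$ for $Q\in\D_k$. The case $k=0$ follows from~\eqref{eq:stokes} and~\eqref{eq:cross}.

Let $Q\in\D_{k+1}$ and $t=2+20k$. By~\eqref{eq:vitali}, there are squares $P\in\D_k$ in $Q[20]$, of total size $\gtrsim r(Q)$, for which the sets $P[t]$ have disjoint projections on one axis. Take any cover of $F\cap Q[t+20]$ by squares $U$. For each chosen $P$,
\[
\sum_{U:\,U\cap P[t]\ne\emptyset}\min\{r(U),r(P)\}\ge c_kr(P).
\]
Sum this over $P$. A fixed $U$ contributes at most $3r(U)$, since all but two of the disjoint projections that meet the projection of $U$ are contained in it. So the cover has total size $\gtrsim r(Q)$.

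For~\eqref{eq:heavy}, note that the sets $Q[62]$ of any one level have bounded overlap.
\end{proof}

\subsection{Trees and bent cuts}
Let $Q$ have level $j\ge1$. Its \emph{horizontal tree} is constructed for $i=j-1,\dots,1$ as follows. The \emph{candidates} of level $j-1$ are all the squares of that level in $Q[3]$. Given the candidates of level $i$, the level $i$ of the tree consists of the heavy ones. Link two of these if their distance is at most $70r_i$, and call the resulting connected components \emph{classes}.

A class is \emph{small} if it has at most $m^2$ members. Let $u$ be the least horizontal coordinate of a point in a small class. Its members that lie to the left of $u+80r_i$ are \emph{trimmed}. They remain in the tree, but the candidates of level $i-1$ are the children of the untrimmed tree squares of level $i$.

A tree square $P$ is a \emph{leaf} if $P[65]$ contains no tree square of level $\ell(P)-1$. Every small class contains a leaf. Indeed, if $P$ is a leftmost member, then all the tree squares of its level in $P[65]$ belong to its class and are trimmed.

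Given a vertical line with coordinate $x$, we label each cell $z\subset Q[3]$ as \emph{left} or \emph{right}. Go through the levels $i=j-1,\dots,0$ until $z$ has a label. On reaching level $i$, the cell $z$ lies in a candidate of that level.
\begin{enumerate}
\item[(a)] If $z\subset R_P$ for some light candidate $P$ of level $i$, take the first such $P$. Label $z$ by the side of the line on which the center of $P$ lies, breaking ties to the right.
\item[(b)] Otherwise $z$ lies in a tree square of level $i$. If its class is small and $x<u+90r_i$, label $z$ right. If its class is small, $x\ge u+90r_i$, and the square is trimmed, label $z$ left. In all other cases pass to level $i-1$.
\end{enumerate}
The process ends by level $0$. It is immediate from the rules that
\begin{equation}\label{eq:true}
\text{a cell labeled at level $i$ and farther than $100r_i$ from the line is labeled by its true side.}
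\end{equation}
The \emph{vertical tree} of $Q$ and the labels for horizontal lines are defined by exchanging the coordinates.

\begin{lemma}\label{lem:boundary}
Suppose that two cells of $Q[3]$ with a common edge $e$ have different labels. Then there is a light candidate $P$ such that $e\in\partial R_P$ and both endpoints of $e$ are within $102r(P)$ of the line.
\end{lemma}

\begin{proof}
Let $i$ be the highest level at which one of the cells, say $z$, is labeled, and let $z'$ be the other cell. By~\eqref{eq:true}, the endpoints of $e$ are within $102r_i$ of the line.

Suppose that no $R_P$, for $P$ a light candidate of level $i$, contains exactly one of $z,z'$. If (a) applied to one cell, it would give both the same label. So (b) applies to both, with the same class, and this class is small because $z$ is labeled. If $x<u+90r_i$, both labels are right. Otherwise $z$ is labeled left and lies in a trimmed square. Then $z'$ is at least $9r_i$ to the left of the line. It is therefore labeled left, either at level $i$ or, by~\eqref{eq:true}, later. This is a contradiction.
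\end{proof}

\subsection{Flagged squares}
For $Q=[a,a+r)\times[c,c+r)$ of positive level, choose independent uniform integers
\[
x^-\in[a-2r,a-r),\quad x^+\in[a+2r,a+3r),\quad y^-\in[c-2r,c-r),\quad y^+\in[c+2r,c+3r),
\]
independently for different $Q$. They define the four \emph{cutting lines} of $Q$. Let $S_Q$ be the set of cells of $Q[3]$ that are labeled right of $x^-$, left of $x^+$, above $y^-$ and below $y^+$. By~\eqref{eq:true}, $S_Q$ contains $Q$ and does not touch the boundary of $Q[3]$.

For a cell $z$ put $a_0(z)=z$, and for $j\ge1$ let $a_j(z)$ be the first $Q$ of level $j$ with $z\in S_Q$. For $Q,Q'$ of levels $j,j-1$, put
\[
S(Q,Q')=\{z:\ a_j(z)=Q,\ a_{j-1}(z)=Q'\}\subset Q[3].
\]
Let $B_Q$ be the event that $S(Q,Q')$ is odd for some $Q'$. Fix a threshold set at $\tau$ for $Q\mapsto\Pr[B_Q]$, and call its members \emph{flagged}. Here only the cutting lines are random.

The event $B_Q$ depends only on the cutting lines of the $O(1)$ squares in $Q[6]$ of positive level $j$ or $j-1$. We call these lines the lines \emph{serving} $Q$, and we call the trees of these squares the trees \emph{serving} $Q$. All these trees lie in $Q[9]$. By~\eqref{eq:fat}, every finite family $\mathcal P$ of squares satisfies
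\begin{equation}\label{eq:hit}
\Pr\Big[\text{a line serving $Q$ meets }\bigcup_{P\in\mathcal P}P[200]\Big]\le\frac{K_b}{r(Q)}\,\pi\Big(\bigcup\mathcal P\Big),
\end{equation}
where $K_b$ depends only on $b$.

\subsection{Tops}
Fix any family $\mathcal C$ of squares, called \emph{crowded}, such that
\begin{equation}\label{eq:crowded}
\sum_{P\in\mathcal C}r(P)\le\frac{\opt}{m^2}.
\end{equation}
Its purpose is to control a variance in Section~\ref{sec:sketch}. A square of a tree is \emph{alive} in that tree if neither it nor any of its ancestors in the tree is crowded.

We define \emph{tops} by descending induction on the level. A flagged square $Q$ is \emph{covered} by a top $Q^*$ of higher level if $Q[20]$ contains a square of level $\ell(Q)$ that is alive in a tree serving $Q^*$. A flagged square that is not covered is a top. Put
\begin{equation}\label{eq:W}
W=|T|+\sum_{Q\text{ top}}\Big(r(Q)+\sum_{\mathcal T\text{ serving }Q}\ \sum_{P\text{ alive leaf of }\mathcal T}r(P)\Big).
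\end{equation}

\begin{proposition}\label{prop:W}
For all choices of the threshold sets, of rectangles satisfying~\eqref{eq:free}, and of $\mathcal C$ satisfying~\eqref{eq:crowded}, we have $W\asymp\opt$.
\end{proposition}

Both halves of the proof use the following lemma. Say that a cell $z$ is \emph{$k$-attached} to $Q$ if $k<\ell(Q)$, $z\subset Q[10]$, and for every $l$ with $k<l\le\ell(Q)-2$ there is a square $P$ of level $l$, alive in a tree serving $Q$, with $z\subset P[1]$. For example, if $P$ is alive in a tree serving $Q$, then its ancestors show that every cell of $P[62]$ is $\ell(P)$-attached to $Q$.

\begin{lemma}\label{lem:mult}
Suppose that $z$ is $k$-attached to a top $Q^*$. Then no top $Q$ with $z\subset Q[10]$ satisfies $k<\ell(Q)\le\ell(Q^*)-2$. In particular, for given $z$ and $k$, there are $O(1)$ tops to which $z$ is $k$-attached.
\end{lemma}

\begin{proof}
For such a $Q$, the square $P$ of level $l=\ell(Q)$ in the definition lies in $Q[11]$, so $Q^*$ covers $Q$. For the last assertion take $Q^*$ of the highest possible level. Only two levels remain, and each contributes $O(1)$ tops.
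\end{proof}

\section{Proof of the lower bound on $W$ in Proposition~\ref{prop:W}}\label{sec:lower}

A \emph{network} is a connected finite union of segments.

\begin{lemma}\label{lem:network}
For every tree there is a network that passes within $70r(P)$ of every alive square $P$ and whose length is at most a universal multiple of
\[
\sum_{P\text{ alive leaf}}r(P)+\sum_{P\text{ crowded tree square}}r(P)+\frac1{m^2}\sum_{P\text{ alive}}r(P).
\]
\end{lemma}

\begin{proof}
Call a crowded tree square a \emph{stop} if it has no crowded strict ancestor in the tree. An \emph{object} is the boundary of an alive leaf or of a stop, and it has the level of that square.

We first show by induction on $i$ that every alive $P$ of level $i$ is within $70r_i$ of an object. This is clear for a leaf. Otherwise $P[65]$ contains a tree square $P'$ of level $i-1$. If $P'$ is alive, use the inductive hypothesis. If not, then $P'$ lies in a stop that does not contain $P$, and the boundary of this stop meets the closure of $P[65]$.

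For $i\ge1$, join two objects when their distance is at most $300r_i$, and let $n_i$ be the number of components. Let $n_0$ be the number of objects. We claim that
\begin{equation}\label{eq:components}
n_i\le\#\{\text{objects of level at least }i\}+m^{-2}\,\#\{\text{alive squares of level }i\}.
\end{equation}
Consider a component all of whose objects have level less than $i$. One of its objects lies in the closure of an alive square $P$ of level $i$, so every object within $70r_i$ of $P$ is in the component. Let $P'$ be linked to $P$. If $P'$ were not alive, it would lie in a stop of level at least $i$ with boundary within $70r_i$ of $P$, which is impossible. So $P'$ is alive, and the objects within $70r_i$ of $P'$ are also in the component.

Continuing along links, we find that the whole class of $P$ is alive, and that all objects within $70r_i$ of it are in the component. The class therefore has no leaf, so it is not small. Different components give different classes, which proves~\eqref{eq:components}.

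Let $j$ be the level of the square whose tree we are considering, so that $n_j\le1$. For $i=1,\dots,j$, connect each component at stage $i$ by adding in total at most $n_{i-1}$ segments of length $O(r_i)$. The objects and these segments form a network, and~\eqref{eq:components} bounds its length as required.
\end{proof}

For a top $Q$, join $\partial Q$ and the networks of the trees serving $Q$ into one network $\Gamma_Q$, at an extra cost $O(r(Q))$. A crowded square occurs $O(m)$ times in trees serving tops. By Lemma~\ref{lem:mult}, a heavy square is alive in $O(1)$ of its occurrences. Hence~\eqref{eq:heavy} and~\eqref{eq:crowded} give
\begin{equation}\label{eq:networks}
\sum_{Q\text{ top}}\operatorname{length}(\Gamma_Q)\lesssim W+\frac{\opt}{m}.
\end{equation}

Only finitely many events $B_Q$ have positive probability. By the local lemma, we can fix all cutting lines so that $B_Q$ fails for every unflagged $Q$. Form a graph on the squares by adding the paths $a_0(z),a_1(z),\dots,a_m(z)$, $z\in T$, modulo $2$. An edge between $Q$ and a lower square $Q'$ remains exactly when $S(Q,Q')$ is odd, and then $Q$ is flagged.

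The vertices of odd degree are the cells of $T$ and an even number of flagged squares of level $m$. The latter are within $O(r_m)$ of one another; pair them by additional edges. In the resulting graph $\mathcal G$, every component contains an even number of points of $T$. The ends of an edge have comparable sizes, and their distance is at most a universal multiple of these sizes.

To each nonisolated vertex $P$ assign a top $t(P)$ with
\[
r(t(P))\ge r(P)\qquad\text{and}\qquad\operatorname{dist}(P,\Gamma_{t(P)})\lesssim r(P).
\]
If $P$ is flagged, take $P$ itself or a top that covers it. Otherwise use the top assigned to a flagged neighbor of $P$ one level higher. For every edge $PP'$ of $\mathcal G$,
\[
\operatorname{dist}(\Gamma_{t(P)},\Gamma_{t(P')})\lesssim\min\{r(t(P)),r(t(P'))\}.
\]

Take a rooted spanning forest of the image of $\mathcal G$ under $t$. Join the network of each nonroot top $Q$ to that of its parent in the forest, at cost $O(r(Q))$. Join each $z\in T$ to $\Gamma_{t(z)}$, at cost $O(1)$. Each tree of the forest now gives a network to which an even number of points of $T$ are assigned. These points lie on a tour of at most twice the length of that network, and alternate edges of the tour match them. By~\eqref{eq:networks}, $\opt\lesssim W+\opt/m$. Since $m$ is large, $\opt\lesssim W$.\qed

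\section{Proof of the upper bound on $W$ in Proposition~\ref{prop:W}}\label{sec:upper}

Call a square $P$ \emph{solid} if $\pi(F\cap P[2])\ge\tau r(P)/b$.

\begin{lemma}\label{lem:even}
Let $S$ be a finite set of cells. Suppose that each $e\in\partial S$ is given a level $i(e)$ such that no endpoint of $e$ lies in a marked square of level at most $i(e)$. Then $S$ is even in each of the following cases.
\begin{enumerate}
\item[(i)] No vertex $p$ of $\partial S$ lies in a solid square whose level is between the least and the greatest value of $i(e)$ on the edges of $\partial S$ at $p$, inclusive.
\item[(ii)] There is a square $Q$ of level $j\ge1$ such that $S\subset Q[3]$, $i(e)=j$ for all $e$, and no square of level $j$ in $Q[4]$ is marked.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:cross} and the local lemma, we can fix the base points with two properties. Every triangle of an unmarked square is even. Also $\chi(\gamma(P,P'))=0$ whenever $P$ is not solid and $P'$ is adjacent to it with $\ell(P')\le\ell(P)$.

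For a lattice point $p$, let $P_k(p)$ be the square of level $k$ containing it. The base point of $P_0(p)$ is $p$. Put
\[
g_i(p)=\sum_{k=0}^{i-1}\chi\big(\gamma(P_k(p),P_{k+1}(p))\big).
\]
Let $e=pp'\in\partial S$ and $i=i(e)$. For $k<i$, the quadrilateral $P_k(p),P_k(p'),P_{k+1}(p'),P_{k+1}(p)$ is a sum of at most two triangles of unmarked squares. Summing over $k$ gives
\begin{equation}\label{eq:lift}
\chi(e)=g_i(p)+g_i(p')+\chi\big(\gamma(P_i(p),P_i(p'))\big).
\end{equation}
In both cases of the lemma, $g_{i(e)}(p)$ is the same for all edges $e\in\partial S$ at $p$. Every vertex has even degree in $\partial S$, so these terms cancel when~\eqref{eq:lift} is summed over $\partial S$.

In case (i), the last term of~\eqref{eq:lift} vanishes. In case (ii), the pairs $P_j(p)P_j(p')$ form a cycle modulo $2$ in the grid of squares of level $j$ in $Q[4]$. This cycle is a sum of triangles of unmarked squares. In either case $\chi(\partial S)=0$, and~\eqref{eq:stokes} applies.
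\end{proof}

Suppose that $\ell(Q)\ge2$. Then $S(Q,Q')$ is a Boolean combination of the sets $S_U$ whose cutting lines serve $Q$. By Lemma~\ref{lem:boundary}, each $e\in\partial S(Q,Q')$ lies on $\partial R_{P_e}$ for a light candidate $P_e$ of a tree serving $Q$, and its endpoints are within $102r(P_e)$ of a line serving $Q$. By~\eqref{eq:free}, they lie in no square of $\D_2$ of level at most $\ell(P_e)$. We keep this notation in the next two proofs.

\begin{lemma}\label{lem:D1}
Every flagged square belongs to $\D_1$.
\end{lemma}

\begin{proof}
Let $Q$ be flagged. If $\ell(Q)=1$, then $Q[3]$ contains a cell $z\in T$. The boundary of $z$ is a sum of four triangles of its parent. One of these is odd with probability at least $1/4$, so the parent is marked and $Q\in\D_1$.

Let $j=\ell(Q)\ge2$ and suppose that $Q\notin\D_1$. Then $\sigma_0(Q)<2\theta$, so no square of level $j$ in $Q[20]$ is marked. By~\eqref{eq:hit}, with probability at least $1-2K_b\theta$ no line serving $Q$ meets $P[200]$ for any marked $P\subset Q[20]$. On this event, an endpoint of $e\in\partial S(Q,Q')$ lies in no marked square of level between $\ell(P_e)$ and $j$. It lies in none of lower level because $\D_0\subset\D_2$. By Lemma~\ref{lem:even}(ii), every $S(Q,Q')$ is even. Hence $\Pr[B_Q]\le2K_b\theta<\tau$, a contradiction.
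\end{proof}

\begin{lemma}\label{lem:tops}
The total size of the tops is $O(\opt)$.
\end{lemma}

\begin{proof}
There are $O(|T|)$ tops of level $1$. Let $Q$ be a top of level at least $2$. Call a square $P$ \emph{good for $Q$} if it is solid, $P\notin\D_2$, and every cell of $P[2]$ is $\ell(P)$-attached to $Q$.

Suppose that some $S(Q,Q')$ is odd. Apply Lemma~\ref{lem:even}(i) with $i(e)=\ell(P_e)$. We obtain edges $e,e'$ of its boundary with a common endpoint $p$, possibly with $e=e'$, and a solid square $P\ni p$ such that
\[
\ell(P_e)\le\ell(P)\le\ell(P_{e'})<\ell(Q).
\]
The first inequality shows that a line serving $Q$ meets $P[200]$. The second shows that $P\notin\D_2$. If all the strict ancestors of $P_e$ in its tree are alive, then they show that $P$ is good for $Q$, since $p\in P_e[1]$. Otherwise one of these ancestors is a crowded square $U\subset Q[9]$, and a line serving $Q$ meets $U[200]$. As $\Pr[B_Q]\ge\tau$, it follows from~\eqref{eq:hit} that
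\begin{equation}\label{eq:good}
r(Q)\lesssim\pi\Big(\bigcup\{P:\ P\text{ good for }Q\}\Big)+\sum_{U\in\mathcal C,\ U\subset Q[9]}r(U).
\end{equation}

For every good $P$, let $Q$ \emph{charge} the cells of $F\cap P[2]$ that lie in no $U[10]$ with $U\in\D_1$ and $\ell(U)\le\ell(P)$. If such a set $U[10]$ meets $P[2]$, then $U\subset P[20]$. Since $P\notin\D_2$, by~\eqref{eq:fat} the excluded cells have projections of length at most $42\theta r(P)\le\tau r(P)/(2b)$. When $P$ is a cell, nothing is excluded. Since $P$ is solid, $Q$ charges $\gtrsim r(P)$ cells of $P[2]$. By~\eqref{eq:vitali} with $t=2$, the first term on the right of~\eqref{eq:good} is at most a universal multiple of the number of cells that $Q$ charges.

Each cell $z$ is charged by $O(1)$ tops. To see this, let $Q^*$ be such a top of the highest level, charging $z$ through a good square of level $k$. If $Q$ also charges $z$, then $z\subset Q[10]$, and $Q\in\D_1$ by Lemma~\ref{lem:D1}. The exclusion rule forces $\ell(Q)>k$. Lemma~\ref{lem:mult} then gives $\ell(Q)\ge\ell(Q^*)-1$.

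Summing~\eqref{eq:good} over the tops therefore gives $O(|F|+m\sum_{U\in\mathcal C}r(U))=O(\opt)$.
\end{proof}

It remains to bound the contribution of the leaves. Put $h(P)=H(F\cap P)\le r(P)$, and for $\ell(P)\ge1$ put
\[
\lambda(P)=\sum_{P'\text{ child of }P}h(P')-h(P)\ge0 .
\]
By telescoping, $\sum_P\lambda(P)\le|F|$.

Fix a tree $\mathcal T$ serving a top $Q$. Let $\mathcal N$ consist of the squares $P'$ such that $P'\subset P[62]$ for some alive $P$ of the same level. Except at the highest level of $\mathcal T$, where $\mathcal N$ has $O(1)$ members, the parent of a member of $\mathcal N$ is in $\mathcal N$. Call a square an \emph{exit} if it is not in $\mathcal N$ but its parent is. Telescoping again gives
\[
\sum_{U\text{ exit}}h(U)\le\sum_{P\in\mathcal N}\lambda(P)+O(r(Q)).
\]

If $P$ is an alive leaf, then every square of level $\ell(P)-1$ in $P[62]$ is an exit. By Lemma~\ref{lem:content}, the sum of $h$ over these squares is $\gtrsim r(P)$. An exit is used in this way by $O(1)$ leaves, all of the same level. Hence
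\[
\sum_{P\text{ alive leaf of }\mathcal T}r(P)\lesssim r(Q)+\sum_{P\in\mathcal N}\lambda(P).
\]
The cells of any $P\in\mathcal N$ are $\ell(P)$-attached to $Q$. By Lemma~\ref{lem:mult}, a square belongs to $\mathcal N$ for $O(1)$ pairs $(Q,\mathcal T)$. Summing over these pairs and using Lemma~\ref{lem:tops}, we get $W\lesssim\opt$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:sketch}

Translate the input, together with its fixed matching, by a uniform vector in $\{0,\dots,r_m-1\}^2$. Only the $\Delta^{O(1)}$ squares within distance $O(r_m)$ of the origin play a role.

\subsection{Making the choices by sampling}
Let $s$ be a large universal multiple of $m$. For every square $Q$ of positive level we draw the following samples. Different stages, including the three in item (2), use independent randomness.
\begin{enumerate}
\item For each triangle of $Q$, draw $s$ triples of base points. The resulting rectangles are the \emph{tests} of $Q$.
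\item For each $k=0,1,2$, draw $s$ vertical and $s$ horizontal uniform lines through $Q[20]$.
\item For each side of $R_Q$, draw $s$ \emph{trial positions} uniformly among the $r(Q)$ available ones.
\item Draw $s$ independent copies of the lines serving $Q$.
\item Select each test of each square $P\subset Q[90]$ with probability $r(P)/r(Q)$.
\end{enumerate}
Items (1), (2) and (4) give empirical estimates of the functions that define our threshold sets. For a threshold $t$, we accept a square if its estimate is at least $3t/2$. In particular, every marked square has an odd test. For each side of $R_Q$, we take the first trial position whose line misses all the squares of $\D_2$ in $Q[20]$. Apply Hoeffding's inequality at each stage, conditionally on the earlier stages. With probability at least $1-1/\Delta$, all these choices are as required in Section~\ref{sec:W}.

Call $Q$ crowded if more than $m^6$ of the tests selected in (5) are odd. Given the tests, the expected number of these is $\mu(Q)/r(Q)$, where
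\[
\mu(Q)=\sum_{P\subset Q[90]}r(P)\cdot\#\{\text{odd tests of }P\}.
\]
A given edge lies on the boundary of $O(s/r_j)$ tests of level $j$ on average. By~\eqref{eq:stokes}, $\E\sum_Q\mu(Q)\lesssim m^3\opt$. So the expected total size of the crowded squares is $O(\opt/m^3)$, and~\eqref{eq:crowded} holds with probability $1-O(1/m)$. By the Chernoff bound, with probability at least $1-1/\Delta$ every uncrowded $Q$ has $\mu(Q)\le2m^6r(Q)$.

Let $\mathcal E$ be the event that all these conclusions hold, so that $\Pr[\mathcal E]\ge0.99$. On $\mathcal E$, Proposition~\ref{prop:W} gives $W\asymp\opt$. Moreover,
\begin{equation}\label{eq:uncrowded}
\sum_{P\in\D_3,\ P\subset Q[30]}r(P)\lesssim m^3\mu(Q)\lesssim m^9r(Q)\qquad\text{for every uncrowded }Q.
\end{equation}
Indeed, if $P\in\D_{k+1}$, then the squares of $\D_k$ in $P[20]$ have total size at least $\theta r(P)$, and a square lies in $P[20]$ for $O(m)$ squares $P$. Apply this for $k=2,1,0$.

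\subsection{Few queries are odd}
Consider some information attached to every square $Q$. We call it \emph{local} if it is determined by the parities of a family $\RR(Q)$ of rectangles with the following two properties. The family depends on the random choices but not on $T$. For every $j$ and every fixed edge $e$, translated with the input,
\begin{equation}\label{eq:local}
\E\,\#\{(Q,R):\ \ell(Q)=j,\ R\in\RR(Q),\ e\in\partial R\}\le\frac{m^{O(1)}}{r_j}.
\end{equation}

\begin{lemma}\label{lem:local}
Whether a square is heavy, whether it is crowded, and whether it is flagged are local.
\end{lemma}

\begin{proof}
The parities of the tests are local, and hence so is membership in $\D_0$. The selection probabilities in item (5) then show that being crowded is local.

We will use the following closure property a bounded number of times. Suppose that each $Q$ draws $m^{O(1)}$ lines, each uniform among $\gtrsim r(Q)$ positions, independently of the translation and of the families that witness some local information. Collect this information for all $P\subset Q[20]$ within distance $m^{O(1)}r(P)$ of one of the lines. The result is local information about $Q$. Indeed, a square $P$ of level $i$ can be chosen by $O(1)$ squares of level $j\ge i$, and each chooses it with probability at most $m^{O(1)}r_i/r_j$. Summing over $i$ gives~\eqref{eq:local}.

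It follows that membership in $\D_1,\D_2,\D_3$ and the rectangle $R_Q$ are local.

To treat flags, cut every square $U$ along the trial positions of all squares $P$ with $U\subset P[1]$. Call the resulting rectangles the \emph{tiles} of $U$; a cell is its own tile. The parities of the tiles are local. Indeed, an edge bounds at most two tiles of level $i$. If it bounds one, then it lies on a grid line of level $i$, which has probability $1/r_i$, or at a trial position of one of $O(1)$ squares of some level $l\ge i$, which has total probability $O(s/r_i)$.

Let $\ell(Q)=j$, and fix one sampled copy of the lines serving $Q$. Partition $Q[3]$ into the maximal squares $U$ of level less than $j$ that are cells or are at distance at least $r(U)$ from all these lines. Each such $U$ is within $10b\,r(U)$ of one of the lines.

By~\eqref{eq:true}, a cell of $U$ that is labeled at a level below $\ell(U)$ receives its true side, and this side is the same throughout $U$. The labeling rules at levels at least $\ell(U)$ treat all cells of a tile of $U$ alike. So $S(Q,Q')\cap U$ is a union of tiles.

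To find out which tiles occur, it suffices to know the heavy squares and the rectangles $R_P$ for the squares $P\subset Q[9]$ with $\ell(U)\le\ell(P)<j$ that are within $O(m^2)r(P)$ of $U$. This is because a search to distance $O(m^2)r(P)$ either finds the whole class of $P$ or shows that it is not small, and these distances form a geometric series over the levels. The closure property now shows that the parities of the sets $S(Q,Q')$, for all $s$ copies, are local. They determine whether $Q$ is flagged.
\end{proof}

From now on, $\RR(Q)$ denotes a family that witnesses Lemma~\ref{lem:local} and also contains the tiles of $Q$.

\subsection{Estimating $W$}
For $0\le k\le m$, repeat the definition of tops using only the flagged squares of level at most $k$. Let $w_k(P)$ be the number of times that $r(P)$ then occurs in~\eqref{eq:W}. Thus $w_0=0$. Put $d_k=w_k-w_{k-1}$ for $k\ge1$, and let $d_0$ be the indicator of the cells of $T$. Then
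\[
W=\sum_{k=0}^m\ \sum_{\ell(P)\le k}r(P)d_k(P).
\]
For $k\ge1$, the value $d_k(P)$ is determined by which squares $Q$ are heavy, crowded or flagged, among those with $\ell(P)-1\le\ell(Q)\le k$ that are within $O(m^2)r(Q)$ of $P$. On $\mathcal E$, this value vanishes unless $P$ is heavy, by Lemma~\ref{lem:D1}. It is $O(1)$ in absolute value by Lemma~\ref{lem:mult}, whose proof applies unchanged to the restricted set of flags.

\begin{lemma}\label{lem:spread}
On $\mathcal E$, every square $V$ of level at most $k$ satisfies
\[
M_k(V):=\sum_{P\subset V}r(P)|d_k(P)|\lesssim m^9r(V).
\]
\end{lemma}

\begin{proof}
The term $P=V$ is $O(r(V))$. Let $P\subsetneq V$ satisfy $d_k(P)\ne0$. Say that a square \emph{changes} if it is a top for exactly one of the indices $k-1,k$. Some square $Q_1$ changes, where either $Q_1=P$ or $P$ is alive in a tree serving $Q_1$.

If $Q_a$ changes and $\ell(Q_a)<k$, then it is covered for exactly one of the two indices. So some square $Q_{a+1}$ of higher level changes, and a tree serving $Q_{a+1}$ has an alive square $A_a\subset Q_a[20]$ of level $\ell(Q_a)$. This chain continues up to level $k$. By induction $P\subset Q_a[10]$, because $A_a\subset Q_{a+1}[9]$ and $Q_a[10]\subset A_a[30]$.

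Let $\ell(P)\le l<k$. If $l<\ell(Q_1)$, consider $P$ and its ancestors in its tree. If $\ell(Q_a)\le l<\ell(Q_{a+1})$, consider $A_a$ and its ancestors in its tree. In either case we find an alive square $U$, of level $l$ or $l-1$, with $P\subset U[30]$.

Take $l=\ell(V)-1$. Only $O(1)$ squares $U$ of these two levels have $U[30]\cap V\ne\emptyset$. Alive squares are uncrowded, so~\eqref{eq:uncrowded} finishes the proof.
\end{proof}

Let $G\le\Delta^3$ be one of $1,2,4,\dots$, and put $p_i=\min\{1,r_i/G\}$. For each $k$, using fresh randomness, keep each square of level $k$ with probability $p_k$. Then keep each child of a kept square of level $i$ with probability $p_{i-1}/p_i$. A square of level $i\le k$ is thus kept with probability $p_i$, and if it is kept then so are its ancestors up to level $k$. Define
\[
Z_G=\sum_{k=0}^m\ \sum_{P\text{ kept for }k}\frac{r(P)d_k(P)}{p_{\ell(P)}} .
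\]

Condition on the earlier randomness, and assume that $\mathcal E$ holds. Then $\E Z_G=W$. Suppose that the smallest square containing $P$ and $P'$ has level $i\le k$. The indicators that they are kept for $k$, divided by their means, have covariance $1/p_i-1\le G/r_i$. If there is no such square, the covariance is $0$. By Lemma~\ref{lem:spread} and~\eqref{eq:heavy},
\[
\operatorname{Var}Z_G\le G\sum_{k=0}^m\ \sum_{\ell(V)\le k}\frac{M_k(V)^2}{r(V)}\lesssim m^{9}G\sum_{k=0}^m\ \sum_{\ell(V)\le k}M_k(V)\lesssim m^{12}G\opt .
\]
Let $G^*$ be the largest power of $2$ not exceeding $\max\{1,\opt/m^{13}\}$. We have $Z_1=W\asymp\opt$. By Chebyshev's inequality and a geometric sum, with probability $1-O(1/m)$,
\begin{equation}\label{eq:accurate}
|Z_G-W|\le W/2\qquad\text{for all }G\le G^*.
\end{equation}

To compute $Z_G$, it suffices to know the parities of the rectangles in $\RR(Q)$ whenever some kept $P$ satisfies $\ell(Q)\in\{\ell(P)-1,\ell(P)\}$ and $\operatorname{dist}(P,Q)\le O(m^2)r(P)$. List these parities in a vector $v_G\in\F_2^N$, where $N\le\Delta^{O(1)}$. This vector is a linear function of $\mathbf 1_T$. A square of level $j$ is used with probability at most $m^{O(1)}r_j/G$, independently of the earlier randomness. By~\eqref{eq:stokes} and~\eqref{eq:local}, the expected number of nonzero entries of $v_G$ is at most $m^{O(1)}\opt/G$. Hence there is $t=m^{O(1)}$, independent of $T$, such that $v_{G^*}$ has at most $t$ nonzero entries with probability at least $0.99$.

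\subsection{The sketch}
We use two standard constructions, both computable in polylogarithmic space for our parameters. A BCH code has a parity check matrix with $N$ columns and $O(t\log N)$ rows that is injective on vectors with at most $t$ nonzero entries~\cite{MS}. From $O(\log N)$ random bits one can generate a vector in $\F_2^N$ whose inner product with any fixed nonzero vector is $1$ with probability at least $1/3$~\cite{NN}.

For every $G$, the sketch $\mathsf S(\mathbf 1_T)$ stores the BCH syndrome of $v_G$ and its inner products with $m$ independent vectors of the second kind. It has $m^{O(1)}$ bits. The estimator searches for a vector with at most $t$ nonzero entries and the stored syndrome, and accepts it if the inner products agree. With probability at least $0.99$, no wrong vector is accepted for any $G$.

Take the least $G$ for which a vector is accepted, and compute $Z_G$. With probability at least $2/3$, all the events above hold, so $G\le G^*$ and $Z_G\asymp\opt$ by~\eqref{eq:accurate}. A universal multiple of $Z_G$ is the required estimate.

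It remains to bound the memory. Apart from the Chernoff bound for item (5), every probability estimate above uses the joint distribution of only $m^{O(1)}$ variables of a given stage at a time. That Chernoff bound holds under $m^{O(1)}$-wise independence with failure probability at most any fixed power of $1/\Delta$~\cite{SSS}. So each stage can be generated by its own $m^{O(1)}$-wise independent family, from $m^{O(1)}$ random bits~\cite{AS}.

A column of $\mathsf S$ is computed by enumerating the queried rectangles. The estimator enumerates the squares and recomputes each predicate from the recovered vector whenever it is needed. The recursions that define trees and tops have depth $O(m)$, and each step stores $m^{O(1)}$ bits. The total memory is $m^{O(1)}$.\qed

\end{document}
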